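# Symplectic Fano four-orbifolds are log del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed symplectic 4-orbifold with isolated singularities, $c_1\cdot[\omega]>0$ and $c_1^2>0$ is Kähler. In particular, monotone symplectic 4-orbifolds with isolated singularities are log del Pezzo surfaces. This settles the Fano case of two questions of Jo and Park. It also shows that the Lagrangian pinwheels in any monotone del Pezzo surface have exactly the types predicted by algebraic degenerations.

## 1. Introduction

Every closed monotone symplectic 4-manifold is a del Pezzo surface, by work of Gromov, McDuff, Taubes, Li–Liu, Liu and Ohta–Ono. We prove the analogous statement for orbifolds. Throughout, orbifolds are closed and connected and have isolated singular points.

**Theorem A.** *Let $(X,\omega)$ be a symplectic 4-orbifold with $c_1\cdot[\omega]>0$ and $c_1^2>0$. Then $\omega$ is Kähler for an orbifold complex structure that makes $X$ a rational projective surface. In particular, if $c_1$ is a positive multiple of $[\omega]$, then $X$ is a log del Pezzo surface.*

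There is no restriction on $b_2$, on the local groups, or on the number of singular points.

**Previous results.** The strongest earlier results we know are the following.

- Evans–Smith [ES] determined the singularities of the orbifolds obtained by collapsing Lagrangian pinwheels in $\mathbb{CP}^2$. Uniqueness of these pinwheels was proved in [ABEHS].
- Li–Ning treated connected symplectic divisors with $(K+D)\cdot[\omega]<0$ in [LN1]. In [LN2] they proved Kählerness for three chains with the numerical data of a weighted projective plane, under an area condition.
- Jo–Park [JP] determined, up to one case, the singularity types of symplectic $\mathbb Q$-homology projective planes with rational double points.

For arbitrary quotient singularities, Jo and Park ask whether the orbifold Euler characteristic is nonnegative. They also pose the symplectic Montgomery–Yang problem: does a simply connected smooth locus allow at most three singular points? We answer both questions when $K\cdot[\omega]<0$. We do not address the case $K\cdot[\omega]\ge0$.

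**Corollary B.** *A symplectic $\mathbb Q$-homology projective plane with $K\cdot[\omega]<0$ has nonnegative orbifold Euler characteristic and at most four singular points. If its smooth locus is simply connected, it has at most three.*

**Corollary C.** *Let $Y$ be a del Pezzo surface with a monotone symplectic form. Then $Y$ contains pairwise disjoint Lagrangian pinwheels of types $(p_i,q_i)$ if and only if some log del Pezzo surface with exactly the singularities $\frac1{p_i^2}(1,p_iq_i-1)$ has a $\mathbb Q$-Gorenstein smoothing diffeomorphic to $Y$.*

So the list of Wahl singularities of Urzúa–Zúñiga [UZ] is also the list of pinwheels. In particular, infinitely many types are absent in each degree $\ge5$. The case $Y=\mathbb{CP}^2$ is the theorem of Evans–Smith.

**Method.** We take our key idea from Adaloglou–Bargalló i Gómez–Hauber [ABH], who build on [ABEHS]. They pass to the minimal resolution and use discrepancies to control how a holomorphic ruling meets the exceptional divisor. The ruling then identifies the pair with a complex one.

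Their ruling is inherited from a known manifold. We have no such manifold, so we find the ruling by a minimal model program for $K+\frac12D$. This part borrows from Miyanishi–Tsunoda peeling and from the Keel–McKernan hunt [KM]. The relevant invariant is the *height* of Palka–Pełka [PP]. We use no classification of log del Pezzo surfaces.

## 2. Pairs and curves

A *pair* $(M,\omega,D)$ consists of a closed symplectic 4-manifold and a union $D$ of embedded symplectic spheres of negative square. The spheres meet transversally and positively, without triple points. The space $\mathcal J(D,\omega)$ of $\omega$-tame almost complex structures making $D$ holomorphic is nonempty and connected.

A *model* of the pair is an integrable complex structure joined to $\mathcal J(D,\omega)$ by a path of almost complex structures. Each structure on the path must make $D$ holomorphic and be tamed by some symplectic form. By convexity, these forms can be chosen to vary smoothly. A symplectic isotopy of $D$ does not affect the existence of a model.

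We identify $H_2$ with $H^2$ and write $K=-c_1$. When $b^+=1$, the *forward cone* is $\{A:A^2>0,\ A\cdot\omega>0\}$. "Curve", "effective" and "nef" refer to $J$-holomorphic curves. A chain of spheres of squares $-b_1,\dots,-b_n$ is written $[b_1,\dots,b_n]$.

A pair is *admissible* if $M$ is rational and:

- **(a)** $(2K+D)\cdot\omega<0$;
- **(b)** $-K=P+\Delta$, where $P$ lies in the forward cone and $\Delta$ is a nonnegative rational combination of components of $D$ and exceptional classes.

**Theorem D.** *Every admissible pair has a model.*

Sections 2–6 prove Theorem D. Besides positivity of intersections and adjunction, we use the following standard facts.

**(F1)** (Taubes' theorem and wall crossing; see [MO, §2].) Let $M$ be rational and $J$ tame. If $A^2-K\cdot A\ge0$, then $A$ or $K-A$ is effective. If $A^2-K\cdot A\ge2$ and $(K-A)\cdot\omega<0$, then $A$ has a representative through every point. So rational classes in the forward cone have effective multiples. Exceptional classes are effective and deformation invariant, and distinct ones pair nonnegatively.

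**(F2)** For generic $J\in\mathcal J(D,\omega)$, every negative curve outside $D$ is an embedded $(-1)$-sphere, called a $(-1)$-curve. Any finitely many of them form a normal crossing divisor with $D$. The same holds along generic paths, because each failure has real codimension at least two.

**(F3)** ([Z], [ABEHS, §4].) An embedded $J$-sphere of square zero is a fibre of a *ruling* $\pi:M\to\Sigma$. We denote a ruling by its fibre class $F$. Its reducible fibres have the combinatorics of iterated blow-ups of a smooth fibre, and
$$b_2(M)=2+\sum_{\text{fibres}}(\#\text{components}-1).\tag{1}$$
In particular:

- a fibre can be contracted onto any component of multiplicity one;
- a $(-1)$-curve in a fibre meets at most two other components of that fibre;
- a reduced reducible fibre contains at least two $(-1)$-curves;
- a non-reduced fibre contains a multiple $(-1)$-curve.

**Lemma 2.1.** *Let $G$ be a normal crossing $J$-holomorphic divisor. At finitely many points of $G$, including its nodes, fix charts in which the branches of $G$ are coordinate axes and $J=i$ at the origin. Then there is an $\omega$-tame integrable structure near $G$ that makes $G$ holomorphic and is standard near the origins of these charts.*

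*Proof.* Along each component, choose a tame complex structure on $TM$ preserving the tangent bundle of the component. Choose also a complex normal bundle and a tubular neighbourhood. Make all these choices standard near the marked points. Extend the standard $\bar\partial$-operator over the normal bundle. It is integrable because the base is a Riemann surface. Transport it to the tubular neighbourhood and use that tameness is an open condition. ∎

**Lemma 2.2.** *For an admissible pair with $b_2\ge3$ there is $J\in\mathcal J(D,\omega)$ with the following properties.*

1. *There are finitely many negative curves. They satisfy the conclusions of (F2), and $J$ is integrable near their union.*
2. *Every nonzero rational nef class of square zero is a multiple of the class of a ruling.*
3. *The cone spanned by the negative curves contains the forward cone, and hence all curves.*

*Proof.* First take $J$ generic. Both $P$ and $\Delta$ have effective multiples. So all but finitely many $(-1)$-curves $E$ satisfy $0\le P\cdot E\le1$. By the Hodge index theorem there are finitely many such classes.

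Let $F$ be primitive and nef with $F^2=0$. Then $-K\cdot F\ge P\cdot F>0$, and this number is even. By (F1), $F$ has a representative through a point lying on no negative curve. The component through that point has nonnegative square and is orthogonal to $F$, so its class is $F$. By adjunction it is an embedded sphere. This proves (2).

Suppose (3) fails. Then some class outside the closed forward cone is nonnegative on all negative curves. Moving it towards $[\omega]$, we find a forward isotropic class that is positive on all negative curves. Rational isotropic rays are dense among isotropic rays, so we may take this class rational. It gives a ruling without reducible fibres, contradicting (1).

Finally apply Lemma 2.1 to the union of the negative curves. Any other curve for the new $J$ pairs nonnegatively with the old negative curves. It therefore pairs nonnegatively with the forward cone, and has nonnegative square. So all three properties hold for the new $J$. ∎

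**Lemma 2.3.** *Let $J$ be as in Lemma 2.2, and let $R'$ be a union of ADE configurations of $(-2)$-curves. Let $T$ be a connected normal crossing divisor disjoint from $R'$. Suppose $T$ supports an effective nef divisor $A$ with $A^2>0$ and $K\cdot A<0$. Then the torsion subgroup of $H_2(M)/\langle R'\rangle$ is generated by at most $b_1(T)$ elements.*

*Proof.* For a prime $p$, the $p$-rank of this torsion group is the dimension of
$$\ker\big(H_2(R';\mathbb F_p)\to H_2(M;\mathbb F_p)\big)\cong H^1(M\setminus R';\mathbb F_p).$$
If it exceeds $b_1(T)$, then $M\setminus R'$ has a connected $p$-fold cover that is trivial near $T$. Complete this to a branched cover and resolve the singularities, obtaining $f:M'\to M$.

The curve $f^{-1}(R')$ is negative definite, so some closed 2-form supported near it is Kähler along it. Adding a small multiple of this form to $f^*\omega$ tames the lifted $J$.

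The $p$ disjoint lifts of $A$ show that $b^+(M')>1$. By Taubes [T], $K_{M'}$ is then effective. But it is negative on each lift of $A$, and these lifts are nef. ∎

## 3. Rulings of height at most four

In this section $M$ is rational and $F$ is a ruling for some $J\in\mathcal J(D,\omega)$. We assume that $J$ is integrable near the reducible fibres, and that these fibres form a normal crossing divisor with $D$. Then $\pi:M\to\Sigma=S^2$ is smooth. It is holomorphic near the reducible fibres and a submersion elsewhere.

Let $H$ be the horizontal part of $D$. The *height* of $F$ is $h=D\cdot F$. By positivity of intersections and Stoïlow's theorem, each component of $H$ is a branched cover of $\Sigma$. Its local degrees are its intersection multiplicities with the fibres.

Suppose $h=4$. A general fibre is then a sphere with four marked points. Its mapping class group acts on its Teichmüller space $\mathbb H$ through $PSL_2(\mathbb Z)$, with finite kernel. Near a reducible fibre, the $j$-invariant of the four points is meromorphic. At a pole of order $n$, the local monodromy is conjugate to $\tau\mapsto\tau+n$. Otherwise it has finite order. Call the reducible fibre *elliptic* if its monodromy in $PSL_2(\mathbb Z)$ has order 2 or 3.

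**Definition.** A ruling is *good* if $h\le3$, or if $h=4$ and both of the following hold:

- it has at most two elliptic fibres;
- it does not have two elliptic fibres whose monodromies are conjugate elements of order 3.

**Lemma 3.1.** *Let $h=4$.*

1. *In an elliptic fibre, $H$ meets a multiple component. If the order is 3, it meets a component of multiplicity 3.*
2. *A fibre with a component $G$ of multiplicity one and $G\cdot H=2$ is not elliptic.*
3. *Let $H$ consist of a section and a trisection. Consider two fibres $[3,1,2,2]$ whose $(-1)$-curves meet the trisection. If the section meets them at opposite ends, their monodromies are not conjugate.*

*Proof.* (1) The map $PSL_2(\mathbb Z)\to S_3=S_4/(\mathbb Z/2)^2$ records the permutation of the four points, and its kernel is torsion-free.

(2) Contract the fibre onto $G$. Two of the four points stay simple. If the other two collide, $j$ has a pole. If they do not, the monodromy is trivial.

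(3) Contract each fibre onto the end met by the section. The trisection becomes a flex $x^3=t$ in one case and a cusp $x^3=t^2$ in the other. These are Kodaira's types II and IV. They give the two different conjugacy classes of order 3 in $PSL_2(\mathbb Z)$. ∎

The next lemma adapts the classical arguments of Stallings and Edmonds for simplifying maps of surfaces.

**Lemma 3.2.** *Let $Z$ be a finite subset of an oriented sphere $\Sigma$, and let $\rho:\pi_1(\Sigma\setminus Z)\to PSL_2(\mathbb Z)$. Assume:*

- *each local monodromy has finite order or is conjugate to $\tau\mapsto\tau+n$ with $n>0$;*
- *at most two local monodromies have order 2 or 3;*
- *no two are conjugate elements of order 3.*

*Then for some complex structure on $\Sigma$ there is a $\rho$-equivariant holomorphic map $\tau$ from the universal cover of $\Sigma\setminus Z$ to $\mathbb H$. The function $j\circ\tau$ has poles exactly at the parabolic points, with the given orders $n$.*

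*Proof.* If there is no parabolic point, the image of $\rho$ is finite cyclic, and we take $\tau$ constant.

Otherwise choose a line $\Lambda$ in the $j$-plane separating $0$ from $1728$. Each component of the preimage in $\mathbb H$ of a complementary half-plane is an ideal $k$-gon, with $k=2$ or $3$. Its stabilizer is generated by the positive rotation $g$ of order $k$.

Since $\mathbb H$ is contractible, there is an equivariant smooth map $f$ with $j\circ f=t^{-n}$ near the parabolic points. We may take $f$ constant near the other points of $Z$, and $j\circ f$ transverse to $\Lambda$. The preimage of $\Lambda$ consists of circles and of arcs joining parabolic points. Near those points $j\circ f$ preserves orientation, so each arc runs from one end of $\Lambda$ to the other.

*Removing circles.* If there is a circle, some complementary region has both a circle and an arc in its boundary. Join them by an embedded path in that region. Along a boundary circuit made of arcs, $f$ visits the sides of the $k$-gon cyclically. So we can slide the end of the path along the circuit until both ends of its image lie on the same side. Now push the image of the path across that side. This band-sums the circle to the arc. Repeating, we remove all circles. We also make each arc map homeomorphically onto $\Lambda$.

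*Filling in the regions.* A region $\Omega$ is now a planar surface whose boundary circuits have degrees $d_i>0$. Put $d=\sum d_i$. Write the monodromy at $z\in Z\cap\Omega$ as $g^{r_z}$ with $0\le r_z<k$. Then $\sum r_z\equiv d \pmod k$. The hypotheses give $\sum r_z\le k$, and therefore $\sum r_z\le d$.

Choose a rational function with poles of orders $d_i$, zeros of orders $r_z$, and all other zeros of order $k$. Restrict it to the preimage of a large disc. This gives a branched covering of the half-plane by $\Omega$, with the given boundary values and with the zeros lying over the cone point.

The covering lifts equivariantly to the $k$-gon, because a homomorphism from $\pi_1(\Omega\setminus Z)$ to $\mathbb Z/k$ is determined by its peripheral values. On the $i$-th circuit the lift differs from $f$ by a power of $g$. We correct this by twisting a collar through a multiple of $2\pi/d_i$.

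These maps glue to a branched covering $\Sigma\to\mathbb P^1$ with an equivariant lift. Pull back the complex structure. ∎

**Proposition 3.3.** *A pair with a good ruling has a model.*

*Proof.* **Step 1: normal form.** Call a fibre *special* if it is reducible or meets $H$ in fewer than $h$ points. There are finitely many.

At a point of $D$ on an irreducible special fibre, choose a chart in which the fibre is $\{w=0\}$ and $J=i$ at the origin. After a linear shear, each branch of $D$ is a graph
$$w=az^k+O(|z|^{k+1}),\qquad a\ne0,$$
by the similarity principle. Cutting off the error term near the origin is a $C^1$-small isotopy of $D$ and creates no intersections. By Lemma 2.1 we can now make $J$ integrable near all special fibres.

The ruling for the new $J$ has no further special fibres. Indeed, (1) accounts for the reducible fibres, Riemann–Hurwitz accounts for the ramification of $H$, and the nodes of $D$ have not moved.

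Suppose $H$ meets an irreducible fibre with local multiplicity at least 3. In holomorphic coordinates $(x,t)$ with $\pi=t$, replace the tangent branch $t=\phi(x)$ by $t=\phi(x)+\epsilon\chi(x)x$. Here $\chi$ is a cutoff function equal to 1 near $0$, and $\epsilon$ is small. The new special fibres avoid the cutoff region, and their local multiplicities are at most 2. Thus, when $h=4$, every irreducible special fibre is a pole of $j$.

**Step 2: fibred structures.** Call an almost complex structure on $M$ *fibred* if it:

- is integrable near the special fibres;
- makes $D$ holomorphic, and makes $\pi$ holomorphic for some complex structure on $\Sigma$;
- induces the given orientations on base and fibres.

Away from the special fibres, $H$ is an unramified multisection. A fibred structure there consists of complex structures on the base and the fibres, and a section of an affine bundle prescribed along $H$. So any germ of fibred structure along the special fibres extends to $M$, and the extensions form a connected set. Paths of germs also extend.

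Every fibred structure is tame, by the Thurston–Gompf theorem [G, Theorem 3.1]. That theorem requires a single cohomology class which, near each fibre, is represented by a closed form taming the structure on $\ker d\pi$. The class $[\omega]$ works. It is positive on every fibre component, and hence is a Kähler class near each special fibre.

Let $\sigma$ be an area form on $\Sigma$. The forms $\omega+\lambda\pi^*\sigma$ with $\lambda\ge0$ are symplectic and positive on $D$. For large $\lambda$ they tame a fibred structure that agrees with $J$ on the fibres and near the special fibres. So it suffices to find an integrable fibred structure, possibly after deforming the germs along the special fibres.

**Step 3: $h\le3$.** The inclusion of $\mathrm{Aut}(\mathbb P^1,h\text{ points})$ in $\mathrm{Diff}^+(S^2,h\text{ points})$ is a homotopy equivalence. So the holomorphic reduction of the structure group, given near the special values, extends over their complement. Extend the $\bar\partial$-operator of the resulting principal bundle. It is integrable because the base is a curve.

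**Step 4: $h=4$.** Apply Lemma 3.2 to the monodromy, with $Z$ the set of special values. It gives a map $\tau$. Near $z\in Z$, the given complex structure has its own Teichmüller map $\tau_z$.

After an isotopy of $\Sigma$ fixing $Z$, the two complex structures on $\Sigma$ agree near $Z$. At a pole of order $n$, normalize the monodromy to be translation by $n$. Then $e^{2\pi i\tau/n}$ and $e^{2\pi i\tau_z/n}$ are both local coordinates, so we can also arrange $\tau=\tau_z$ there.

Now let $z$ not be a pole. Its fibre is reducible, so it forms a normal crossing divisor with $H$. We deform the germ $Y$ of $M$ along this fibre until $\tau_z=\tau$.

Let $n$ be the order of the local monodromy as a mapping class, and put $t=u^n$. Both $\tau_z$ and $\tau$ become $\mathbb Z/n$-equivariant holomorphic maps on a $u$-disc. Interpolate linearly between them in a disc model of $\mathbb H$ centred at a fixed point of the monodromy. Pulling back the universal curve gives $\mathbb P^1$-bundles $W_s$, $s\in[0,1]$, over the $u$-disc. Each has four disjoint sections and a $\mathbb Z/n$-action.

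Give $Y$ and $W_0/(\mathbb Z/n)$ the boundary consisting of $H$ and the reduced central fibre. The two pairs are bimeromorphic, agree over the punctured disc, and are log canonical. The second has relatively ample log canonical class. It is therefore the relative log canonical model of the first, and so it is a contraction of $Y$. Hence there is a finite invariant set $\Xi$ in the central fibre of $W_0$ such that $(W_0\setminus\Xi)/(\mathbb Z/n)$ is an open subset of $Y$.

Choose equivariant diffeomorphisms $W_0\to W_s$ over the disc that preserve the sections and are holomorphic near $\Xi$. To obtain them, patch local lifts of $\partial_s$ that are tangent to the sections and holomorphic near the tracks of $\Xi$, average over $\mathbb Z/n$, and integrate. The pulled-back complex structures do not change near $\Xi$. So they define a path of fibred germs on $Y$, and at its end $\tau_z=\tau$.

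Finally, $\tau$ and the monodromy define a holomorphic family of four-pointed spheres over $\Sigma\setminus Z$. Near $Z$ it is isomorphic to our family, respecting markings. The identity component of $\mathrm{Diff}(S^2,4\text{ points})$ is contractible, so this isomorphism extends to a fibrewise diffeomorphism. This gives an integrable fibred structure. ∎

## 4. Two reductions

Let $S$ be a model of an admissible pair. By (b) and (F1), $-K_S$ is big, and $S$ is a rational projective surface.

The Bogomolov–Sommese theorem says that $\Omega^1_S(\log\Gamma)$ has no big line subsheaf when $\Gamma$ has simple normal crossings. By Serre duality,
$$H^2(S,T_S(-\log\Gamma))=0\tag{2}$$
for every such $\Gamma$; compare [HP, Proposition 3.1]. So $(S,D)$ has a smooth versal deformation space.

We call a very general small deformation a *general model*. Every curve on a general model deforms in all directions of the family, with constant intersection multiplicities along $D$. The reason is that the failures lie in countably many proper analytic subsets.

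**Lemma 4.1.** *On a general model, every negative curve outside $D$ is a $(-1)$-curve. In particular $[\omega]$ is nef.*

*Proof.* Suppose $\Gamma\not\subset D$ is a negative curve with $K\cdot\Gamma\ge0$. Let $D^-$ be the union of the components of $D$ of square at most $-2$, and put $Z=D^-+\Gamma$.

A curve on which $K$ is nonnegative is orthogonal to the positive part $P_S$ of the Zariski decomposition of $-K$. Thus $(K+Z)\cdot P_S<0$, and
$$h^1(\mathcal O_Z)=h^0(K+Z)=0.$$
So $Z$ is a simple normal crossing forest of rational curves.

By (2), $H^1(T(-\log D^-))$ surjects onto $H^1(N_\Gamma)\neq0$. Also $H^1(T(-\log D))$ surjects onto $H^1(T(-\log D^-))$, since the omitted components are $(-1)$-curves. So $\Gamma$ fails to deform in some direction, a contradiction. ∎

**Lemma 4.2.** *Let $(M,\omega,D)$ be admissible, and let $C\subset D$ be a component of square $-1$. Put $D'=D-C$. Then $(M,\omega,D')$ is admissible. If it has a model, so does $(M,\omega,D)$.*

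*Proof.* Admissibility is clear.

Consider any tame structure making $D'$ holomorphic for which all negative curves outside $D'$ are $(-1)$-curves. Some component of an effective representative of $[C]$ pairs negatively with $[C]$. This component cannot lie in $D'$, have nonnegative square, or be another exceptional class. So $[C]$ is represented by a $(-1)$-curve.

In particular, a general model $S$ of $(M,\omega,D')$ contains such a curve $C_1$. We claim that $\Gamma=D'+C_1$ has normal crossings.

We first prove (2) for this $\Gamma$, where $T(-\log\Gamma)$ denotes the locally free sheaf of vector fields tangent to $\Gamma$. If (2) fails, $\Omega^1(\log\Gamma)\otimes K$ has a nonzero section $\alpha$ away from the singular points of $\Gamma$.

These singular points have types A and D, so $(S,\frac12\Gamma)$ is klt. By (a) and Lemma 4.1, $K+\frac12\Gamma$ is not pseudoeffective. So its minimal model program ends in a Mori fibre space. There are two cases.

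- *The base is a curve.* A general fibre has $\Gamma\cdot F\le3$. On it, $\Omega^1(\log\Gamma)\otimes K$ is an extension of $\mathcal O(\Gamma\cdot F-4)$ by $\mathcal O(-2)$. Hence $\alpha=0$.
- *The base is a point.* A klt surface pair with coefficients $\frac12$ is an orbifold $\mathcal Z$, with isotropy of order 2 along the boundary. Here $-K_{\mathcal Z}$ is ample. Substituting $z=w^2$ transversally to the boundary turns $\alpha$ into a holomorphic section of $\Omega^1_{\mathcal Z}\otimes K_{\mathcal Z}$. It extends over the finitely many remaining points by Hartogs' theorem. The orbifold Akizuki–Nakano theorem gives $H^0(\Omega^1\otimes\mathcal L^{-1})=0$ for ample $\mathcal L$ on a surface. Hence $\alpha=0$.

Now put $W=D'|_{C_1}-(D'|_{C_1})_{\rm red}$. The local equations $y(y-x^k)$ and $xy(y-x^k)$ of $\Gamma$ give an exact sequence
$$0\to T(-\log\Gamma)\to T(-\log D')\to N_{C_1}(-W)\to0.$$
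Since $S$ is general, $\Gamma$ deforms locally trivially in all directions. So the first map is surjective on $H^1$. With (2), this gives $H^1(N_{C_1}(-W))=0$. As $N_{C_1}$ has degree $-1$, we get $W=0$. This proves the claim.

Join $\mathcal J(D,\omega)$ to $S$ by a generic path of tame structures making $D'$ holomorphic. At each time $[C]$ has a unique representative, a $(-1)$-curve, which is automatically regular. By (F2) it forms a normal crossing divisor with $D'$. This isotopy carries $D$ to $\Gamma$. ∎

**Lemma 4.3.** *Let $(M,\omega,D)$ be admissible, with all components of square at most $-2$. Let $E$ be a $(-1)$-curve such that $D+E$ has normal crossings. Suppose $E$ meets at most two components of $D$, once each. Then blowing down $E$ gives an admissible pair. If that pair has a model, so does $(M,\omega,D)$.*

*Proof.* After a small isotopy, $D$ meets $E$ in fibres of a standard neighbourhood. The blow-down is then a pair $(M',\omega',D')$, and
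$$(2K'+D')\cdot\omega'=(2K+D)\cdot\omega+(D\cdot E-2)\,\omega(E)<0.$$
Condition (b) pushes forward. Indeed, an exceptional class maps to zero, to an exceptional class, or into the closed forward cone.

Take a path to a model of $(M',\omega',D')$. We may assume that it is integrable near the blown-down point, where $D'$ consists of at most two coordinate axes. Blow up that point along the path. The lifted structures are tamed by the pulled-back forms plus a small multiple of a form positive on $E$. This gives a model of $(M,\omega,D)$. ∎

## 5. A minimal counterexample

Suppose Theorem D fails. Choose a counterexample with minimal $b_2$, and then with the fewest components.

If $b_2=1$, then $D=0$ and $M=\mathbb{CP}^2$ is Kähler. If $b_2=2$, there is a ruling for which any negative curve is the unique negative section [AM]. This ruling has height at most one, so Proposition 3.3 applies.

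Thus $b_2\ge3$. Fix $J$ as in Lemma 2.2. By Sections 3 and 4, all components of $D$ have square at most $-2$, there is no good ruling, and:

> **(∗)** Every $(-1)$-curve $C$ has $C\cdot D\ge3$ or is a *loop*. A loop meets one component of $D$ twice and meets no other component.

We will reach a contradiction.

Let $\mathcal E$ be a negative definite set of curves. The orthogonal projection to $\mathcal E^\perp$ of any other curve is that curve plus a nonnegative combination of $\mathcal E$. By Lemma 2.2 these projections span a polyhedral cone, which contains the forward cone of $\mathcal E^\perp$. So if $\dim\mathcal E^\perp\ge2$, each extremal ray is of one of two kinds:

- it is spanned by the projection of a curve $\Gamma$ with $\mathcal E+\Gamma$ negative definite;
- it is nef of square zero, and contains the class of a ruling.

Let $Q$ be the projection of $-(K+\frac12D)$ to $\mathcal E^\perp$. Start with $\mathcal E=\emptyset$, where $Q\cdot\omega>0$ by (a). As long as $Q\cdot\omega>0$, the class $Q$ is positive on some extremal ray. A ruling on that ray would have height at most 3. So the ray is of the first kind, and we add $\Gamma$ to $\mathcal E$. This adds an effective class to $Q$, so $Q\cdot\omega$ stays positive. We continue until $\dim\mathcal E^\perp=1$.

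We describe $\mathcal E$ using four kinds of configuration.

- A *Du Val configuration* is an ADE configuration of $(-2)$-curves that is a connected component of $D$.
- An *even chain* is a chain $[2,\dots,2]\subset D$ that meets the rest of $D$ exactly once, at an end. That end is its *head*.
- An *odd chain* is a connected component $[3,2,\dots,2]$ of $D$. Its $(-3)$-curve is its *head*.
- A *cusp chain* is a chain $[2,1,3,2,\dots,2]$ in which only the $(-1)$-curve is not in $D$. It meets the rest of $D$ exactly once, on the $(-1)$-curve.

The final strings of 2's in odd chains and cusp chains may be empty. A cusp chain blows down to a smooth point. The curve that met it acquires a cusp of multiplicity two there.

An even chain of length $n$ has *index* $m=2n+2$, and an odd chain of length $n$ has index $m=2n+1$. Give the $j$-th curve, counted towards the head, the coefficient $c=j/m$. The coefficients of heads are thus
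$$\tfrac14,\tfrac13,\tfrac38,\dots\quad\text{(even)},\qquad \tfrac13,\tfrac25,\tfrac37,\dots\quad\text{(odd)}.$$
Put $c=0$ on Du Val configurations.

Suppose $\mathcal E$ consists of such configurations. Blow down the cusp chains to obtain $V$. Let $R=\sum R_i$ be the rest of $\mathcal E$, and let $B$ be the image of the rest of $D$. Intersecting with each $R_i$ shows that
$$Q=-\Big(K_V+\tfrac12B+\sum c(R_i)R_i\Big).\tag{3}$$
We write $c\cdot A=\sum c(R_i)\,R_i\cdot A$.

The following observation comes from testing the intersection form on small subconfigurations.

> **(ND)** Let $C$ be a $(-1)$-curve and $R'\subset R$, with $C+R'$ negative definite. Then $C$ meets at most two components of $R'$, once each, and at most one of them is a $(-2)$-curve. If $C$ meets both a $(-3)$-curve and a $(-2)$-curve of $R'$, the latter has no $(-2)$-neighbour in $R'$.

**Lemma 5.1.** *At every stage, each connected component of $\mathcal E$ is of one of the four kinds.*

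*Proof.* We argue by induction. Let $\Gamma$ be the curve being added, so $Q\cdot\Gamma>0$.

Suppose $\Gamma\not\subset D$. Then $\Gamma$ is a $(-1)$-curve, and it misses the cusp chains by negative definiteness. By (3),
$$\tfrac12B\cdot\Gamma+c\cdot\Gamma<1.$$
By (∗) and (ND), $\Gamma$ meets $B$ once and meets two components of $R$. Their coefficients sum to less than $\frac12$. So one is a $(-3)$-curve. The other is a $(-2)$-curve with $c<\frac16$ and no $(-2)$-neighbour, which must be a Du Val configuration $A_1$. We obtain a cusp chain.

Suppose $\Gamma\subset D$. If it met a cusp chain, its image in $V$ would have negative square and positive arithmetic genus. Adjunction and (3) would then give $Q\cdot\Gamma<0$. So within $\mathcal E$ it meets only even chains, say of lengths $n_1,\dots,n_k$. Put $b=-\Gamma^2$ and $\nu=(B-\Gamma)\cdot\Gamma$. The inequality $Q\cdot\Gamma>0$ reads
$$b+\nu+\sum\frac{n_i}{n_i+1}<4.$$
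If $b=3$, then $\nu=0$ and $k\le1$, and we obtain an odd chain. If $b=2$ and $\nu=1$, then $k\le1$, and we obtain an even chain. If $b=2$ and $\nu=0$, we obtain a Du Val configuration. ∎

Now consider the last stage, where $R^\perp\subset H_2(V;\mathbb R)$ is a line. From now on $K=K_V$. Write $\hat A$ for the projection of a class $A$ to this line, and put
$$L=-\hat K=-K-\sum_{\text{odd chains}}c(R_i)R_i,\qquad \hat B=\beta L.$$
The class $Q=L-\frac12\hat B$ is forward. Hence $L$ is forward and $0\le\beta<2$.

A component $B_j$ of $B$ misses the odd chains, so $-K\cdot B_j=L\cdot B_j>0$. Its strict transform in $M$ is a sphere of square at most $-2$. So $B_j$ must have a cusp. Then $K+B_j$ is effective by (F1), and so $\hat B_j=\beta_jL$ with $\beta_j\ge1$. Since $\beta<2$, the divisor $B$ is zero or irreducible.

We have therefore obtained a *terminal triple* $(V,R,B)$, by which we mean the following data.

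- $M\to V$ is a sequence of blow-downs, and the image of the uncontracted part of $D$ is $R+B$.
- $R$ has $b_2(V)-1$ components. It consists of Du Val configurations, even chains and odd chains of $R+B$.
- $B$ is zero, or is an irreducible singular rational curve. The centres of $M\to V$ are exactly its singular points, and these are double points off $R$.
- Each singular point is a cusp or a point $y^2=x^{2k}$, and $M\to V$ is its minimal simple normal crossing resolution. If $B$ has a node, then $B^2=1$.
- The class (3) is forward.

Double points other than cusps will arise only in §6.2.

## 6. Terminal triples do not exist

### 6.1. Tools

Let $(G_{ik})$ be the inverse of the matrix $(-R_i\cdot R_k)$. Its entries are nonnegative. For every class $A$,
$$\hat A^2=\frac{(L\cdot A)^2}{L^2}=A^2+\sum G_{ik}(A\cdot R_i)(A\cdot R_k).\tag{4}$$
Put $w(R_i)=G_{ii}$. A $(-2)$-curve has $w\ge\frac12$, with equality only if it is isolated in $R$. If it has a $(-2)$-neighbour, then $w\ge\frac23$. An even head has $w=2c$, and an odd head has $w=c$. Summing over the odd chains, of indices $m$, we have
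$$L^2=K^2+\sum\frac{m-1}{2m}.\tag{5}$$

**(T1)** A negative curve $C\not\subset R$ of $V$ has $-K\cdot C\ge L\cdot C>0$, so it is a $(-1)$-curve. It satisfies
$$\tfrac12B\cdot C+c\cdot C<1.$$
In particular it misses the singular points of $B$. So (∗) holds for $C$, with $R+B$ in place of $D$. Also $C+R$ is not negative definite, since its rank is $b_2(V)$.

**(T2)** Fix a component $R_0\subset R$ and project the cone of curves to the plane $(R-R_0)^\perp$. One extremal ray comes from $R_0$. The other gives either a ruling for which $R_0$ is the only horizontal component of $R$, or a $(-1)$-curve $C$ with $C+R-R_0$ negative definite.

**(T3)** A ruling $F$ of $V$ pulls back to a ruling of $M$ of height $(R+B)\cdot F$. Since $Q\cdot F>0$, we have $B\cdot F\le3$.

If the height is 4, only reducible fibres of $V$ can be elliptic. Indeed, a smooth fibre through a singular point of $B$ becomes a negative curve $G\not\subset D$. So $G$ is a $(-1)$-curve with $G\cdot H=2$, and Lemma 3.1(2) applies.

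If $k$ components of $R$ are horizontal, then (1) gives
$$\sum_{\text{reducible fibres of }V}\big(\#\{(-1)\text{-curves}\}-1\big)=k-1.\tag{6}$$

**(T4)** *If $R\cdot F=1$, every reducible fibre of $V$ is $[2,1,2]$ or $[3,1,2,2]$, and $B$ meets its $(-1)$-curve.*

By (6) the fibre has a single $(-1)$-curve. This curve is multiple, so it misses the section in $R$. By (∗) it meets $B$ and two other fibre components. Its multiplicity is then at most 3, which leaves only the two listed fibres.

**(T5)** *If $R\cdot F\le2$, $B\cdot F=2$, and every $(-1)$-curve meets $B$, then $F$ is good.*

Indeed, $B$ ramifies in each non-reduced fibre, and a rational double cover has two branch points. Now use Lemma 3.1(1).

### 6.2. Reduction to $B\ne0$

Assume $B=0$. Then $V=M$ and $R\ne0$.

**Case 1: there is no odd chain.** Here $L=-K$, and $d=K^2\ge1$. Apply (T2) to any $R_0$.

A ruling would satisfy $w(R_0)(R_0\cdot F)^2=4/d$ by (4). It would have height at most 2. So we get a curve $C$. By (ND) and (∗), $C\cdot R_0\ge2$. Then (4) gives
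$$1+\frac1d\ge4w(R_0)\ge2.$$
Hence $d=1$, the curve $R_0$ is isolated, and $C$ is a loop. As $R_0$ was arbitrary, $R=8A_1$.

The lattice $\langle C,R_0\rangle^\perp$ has discriminant 2. So its quotient by the other seven curves is $(\mathbb Z/2)^3$. This contradicts Lemma 2.3 with $T=A=C+R_0$.

**Case 2: there is an odd chain.** Apply (T2) to the head $R_0$ of an odd chain of maximal index $m$. Put $c_0=c(R_0)=\frac{m-1}{2m}$.

Suppose we get a ruling, of height $x\ge4$. Then $L\cdot F=2-c_0x>0$, and
$$L^2=\frac{(2-c_0x)^2}{c_0x^2}.$$
If $x=4$, then $L^2=\frac1{2m(m-1)}$, whereas (5) has odd denominator. Otherwise $x=5$ and $m=3$. Then $L^2=\frac1{75}$, whereas $3L^2$ is an integer by (5).

So we get a curve $C$. By (∗) and (ND), it meets $R_0$, and it meets $(-2)$-curves at most once. By (T1) it meets $(-3)$-curves at most twice. There are three possibilities.

*(i) $C\cdot R_0=2$.* Any other component met by $C$ has coefficient less than $1-2c_0=1/m$. So it lies in a Du Val configuration. By negative definiteness, that configuration is a chain met at an end. Contract $C$, together with this chain if there is one. Then $R_0$ acquires a double point $y^2=x^{2k}$. If $k=1$, the image of $R_0$ has square 1.

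*(ii) $C$ meets $R_0$, another $(-3)$-curve $R_2$, and an isolated $(-2)$-curve $R_1$.* Contract the cusp chain formed by $R_1$, $C$ and the chain of $R_2$. Then $R_0$ acquires a cusp.

In both (i) and (ii), the image of $R_0$ is a new nonzero $B$. The rest of its chain, if any, becomes an even chain. The projection of $-(K+\frac12R_0)$ to $(R-R_0)^\perp$ is positive on $R_0$. On $C$ it equals $0$ in (i) and $\frac12-c(R_2)>0$ in (ii). So it is positive on the interior of the cone, and the new class (3) is forward. We have produced a terminal triple with $B\neq0$.

*(iii) $C$ meets $R_0$, another $(-3)$-curve $R_2$, and a non-isolated $(-2)$-curve $R_1$.* We show that this is impossible.

By (ND), $R_1$ lies in a chain $[3,2]$. So $c(R_1)=\frac15$, $w(R_1)=\frac35$ and $m\ge5$. By (T1), $c(R_2)=\frac13$ and $m\le13$. We find
$$L\cdot C=\frac{15-m}{30m},\qquad \hat C^2\ge\frac{13m-15}{30m},$$
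with equality when $m\ge7$.

For $m=5$ this gives $0<L^2\le\frac1{75}$, although $15L^2$ is an integer. For $m=7,9,11,13$ it gives, respectively,
$$L^2=\frac8{3\cdot5\cdot7\cdot19},\quad\frac1{9\cdot5\cdot17},\quad\frac1{2640},\quad\frac1{11\cdot1365}.$$
Only the last value is compatible with (5). So $m=13$. Comparing the 11-parts in (5), the number $r$ of chains of index 11 satisfies $5r\equiv1\pmod{11}$. Hence $r\ge9$.

Let $R_3$ be the neighbour of $R_1$, and let $R_4,R_5$ follow $R_0$ in its chain. Then
$$F=R_3+3R_1+5C+2R_0+R_4$$
is a ruling. The horizontal components of $R$ are $R_2$ and the section $R_5$.

A reducible fibre with a single $(-1)$-curve must contain a neighbour of $R_5$ in $R$. Apart from the displayed fibre, there is at most one such fibre. By (6), there are therefore at most two other reducible fibres, with at most three $(-1)$-curves between them. Removing these $(-1)$-curves leaves at most five connected pieces. They cannot contain nine chains of index 11.

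We may now assume $B\ne0$. Put
$$N=K+B,\qquad e=-K\cdot B=\beta L^2.$$
The class $N$ is effective by (F1). It has degree 1 on heads, and degree 0 on the other components of $R$, which we call *ordinary*. The number $e$ is a positive integer. Hence $L^2>\frac12$, and $B^2\ge1$ by adjunction.

### 6.3. Every $(-1)$-curve meets $B$

Suppose $C$ is a $(-1)$-curve with $B\cdot C=0$. Put $\ell=L\cdot C$. Then
$$v:=\beta\ell=\hat B\cdot C=2\sum_{\text{even chains}}c(R_i)\,R_i\cdot C.$$
This is positive, so $C$ meets an even chain.

**Case 1: $C$ meets $(-2)$-curves at least twice.** First suppose that $C$ meets one of them twice, or meets two adjacent ones. Let $T$ be the sum of $C$ and these one or two curves. Then $T^2\ge1$ and $0\le T\cdot B\le1$. The Hodge index theorem forces $T=B$ in homology. But $T\cdot C>0$, a contradiction.

So any two $(-2)$-curves $R_1,R_2$ met by $C$ give a ruling $F=R_1+2C+R_2$. Since $N\cdot F\ge0$, both are heads. Thus $C$ meets only heads. By (T1) it meets exactly three, $R_1,R_2,R_3$. Their coefficients sum to less than 1, so we may assume $c(R_1)=\frac14$, that is, $R_1$ is an isolated $(-2)$-curve.

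Suppose $R_2$ is also an isolated $(-2)$-curve. Then $F$ has $B\cdot F=2$ and $R\cdot F=R_3\cdot F=2$. By (6), all components of multiplicity one in reducible fibres lie in $R$. The head $R_3$ has at most one neighbour in $R$, so it ramifies in every reducible fibre. There are therefore at most two such fibres, and $F$ is good.

Otherwise, (4) gives $\hat C^2=v-\ell$, and hence
$$\frac1e=\frac1\ell-\frac1v.$$
If all three heads are even, then $\ell=1$ and $\frac{11}6\le v<2$. This gives $2<e<3$. If one head is odd, then $\frac12<\ell\le\frac23$ and $\frac76\le v<2\ell$. This gives $1<e<2$. Both contradict the integrality of $e$.

**Case 2: $C$ meets $(-2)$-curves exactly once.** Call that curve $R_1$. It lies in an even chain. By (T1), $C$ meets $(-3)$-curves exactly twice, say $R_0$ and $R_2$. So $\ell\le\frac13$, and (4) gives
$$w(R_1)-\ell\le\hat C^2=\frac{\ell^2}{L^2}<2\ell^2.$$
If $R_0=R_2$, the left side can be increased by $\frac23$, which is impossible. If $\ell<\frac13$, then $\ell\le\frac4{15}$, which is impossible since $w(R_1)\ge\frac12$. So $\ell=\frac13$ and $w(R_1)<\frac59$. Hence $R_0,R_1,R_2$ are distinct and isolated in $R$, and
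$$\hat C^2=\tfrac16,\qquad L^2=\tfrac23,\qquad\beta=\tfrac32.$$

Since $N\cdot C=-1$, the class $N-C$ is effective. It is orthogonal to $L$, so it is supported on $R$. It is also nonnegative on each component of $R$. Hence $N=C$, and there are no other heads.

By (5), $K^2=0$. So $R'=R-R_0-R_1-R_2$ is Du Val of rank 6. The tree $T=C+R_0+R_1+R_2$ spans a lattice of discriminant 3. Lemma 2.3, with $A$ a multiple of $\hat C$, shows that $R'$ spans the orthogonal complement of this lattice. So $R'$ has discriminant 3, and $R'=E_6$.

Apply (T2) to the trivalent curve $\sigma$ of $E_6$. The values of $w$ on $E_6$ are $6$ at $\sigma$, $2$ on the short arm, and $\frac{10}3,\frac43$ on each long arm.

Suppose we get a $(-1)$-curve $C'$. It must meet $E_6$, since $C'+R$ is not negative definite. By (4), every component it meets has
$$w\le1+\tfrac32(L\cdot C')^2\le\tfrac52.$$
So $C'$ misses $\sigma$. By (∗) and (ND) it then meets a $(-3)$-curve, which improves the bound to $\frac53$. So it meets the tip of a long arm. This contradicts (ND).

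We therefore get a ruling $F$. It has $L\cdot F=2$, so $\sigma\cdot F=1$ by (4), and $B\cdot F=3$. By (T4), the three arms lie in fibres $[2,1,2]$, $[3,1,2,2]$ and $[3,1,2,2]$. So the total ramification of $B$ is at least $1+2+2=5$. But a rational triple cover has total ramification 4.

Both cases are impossible. Hence every $(-1)$-curve $C$ satisfies
$$B\cdot C=1,\qquad N\cdot C=0,\qquad C\cdot R\ge2,\qquad c\cdot C<\tfrac12.\tag{7}$$
So $C$ meets heads at most once, and it meets an ordinary curve. The effective class $N$ is nonnegative on all negative curves, so it is nef.

### 6.4. The case $R=0$

Here $b_2(V)=1$, and $B$ has degree at most 5 with respect to the line class $\mathsf h$. Let $V_1$ be the blow-up of one singular point of $B$, with exceptional curve $E$. Adjunction shows that $F=\mathsf h-E$ is nef, so it is a ruling.

Only $B$ and possibly $E$ are horizontal components of $D$. So the height is at most $3+1$. At most one centre of $M\to V_1$ lies on $E$. If the height is 4, the argument of (T3) shows that only the fibre through this centre can be elliptic. So $F$ is good.

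From now on $R\ne0$.

### 6.5. The case $N=0$

Now $R$ is Du Val and $B=-K$. Put $d=K^2$, so $1\le d\le8$. The curve $B$ has arithmetic genus one, so it has one ordinary cusp or one node. Apply Lemma 2.3 to its total transform.

If $B$ is cuspidal, $R$ is a basis of the lattice $K^\perp$. For $d\le6$, a Weyl group element carries $R$ to the standard simple roots
$$\mathsf h-E_1-E_2-E_3,\qquad E_i-E_{i+1}.$$
In that basis, $F=\mathsf h-E_1$ is nonnegative on all components of $R$ and on all exceptional classes. So it is a ruling, with $R\cdot F=1$. For $d=7$, the lattice $K^\perp$ is not a root lattice. For $d=8$, the lattice is that of the Hirzebruch surface $\mathbb F_2$, and again there is a ruling with $R\cdot F=1$.

If $B$ is nodal, then $d=1$, $K^\perp=E_8$, and $E_8/\langle R\rangle$ is cyclic. If $R=aA_1+bA_2$, this group would be killed by 6 and have order $\sqrt{2^a3^b}\ge9$. So some connected component of $R$ has rank at least 3.

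The lattice of that component contains a class $y$ with $y^2=-4$, all $y\cdot R_i\ge0$, and $y\cdot R\le2$. In Bourbaki's notation for fundamental weights, take:

| Type | $A_n$ | $D_n$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $y$ | $\varpi_2+\varpi_{n-1}$ | $2\varpi_1$ | $\varpi_1+\varpi_6$ | $\varpi_6$ | $\varpi_1$ |

Every $(-1)$-curve has class $-K+\alpha$ for a root $\alpha$, and $|y\cdot\alpha|\le2$ by Cauchy–Schwarz. So $F=-2K+y$ is a ruling with $R\cdot F\le2$.

In both cases $F$ is good by (T5).

### 6.6. The case $N\ne0$, $N^2=0$

Here $N$ is a multiple of a ruling class $F$, with $B\cdot F=2$. The horizontal components of $R$ are the heads $S_1,\dots,S_s$, and they are sections. From $Q\cdot F>0$ we get $\sum c(S_i)<1$, so $s\le3$. If $s\le2$, then $F$ is good by (T5).

Let $s=3$. One head, say $S_1$, has coefficient $\frac14$ and is isolated in $R$. So in each reducible fibre it meets a $(-1)$-curve of multiplicity one. Since $B\cdot F=2$, the fibre is a chain $[1,2,\dots,2,1]$.

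Each end of this chain meets at most one head, and so does its interior. So each meets exactly one. The interior is therefore the chain of $S_2$ or of $S_3$, with the head removed.

Contract every reducible fibre onto the interior component that meets a head. The three sections remain disjoint, and now $b_2=2$. So all three have square zero.

The square of $S_2$ has increased only in the fibre attached to $S_3$, and by at most the length of that fibre's interior. So the chain of $S_3$ has length at least 3. By symmetry, so does the chain of $S_2$. Then
$$\sum c(S_i)\ge\tfrac14+\tfrac38+\tfrac38=1,$$
a contradiction.

### 6.7. The case $N^2>0$

Put $\nu=N^2$. Every ruling $F$ has $N\cdot F>0$, so $N\cdot F=1$ and $B\cdot F=3$. Since $Q\cdot F=\frac12-c\cdot F>0$, the heads have total degree at most 1 on $F$.

The ordinary curves also have total degree at most 1. Otherwise a sum $\gamma$ of one or two of them has $x=\gamma\cdot F\ge2$ and $\gamma^2\ge-4$. The class $\gamma-x(N-\nu F)$ is orthogonal to $N$ and has square $\gamma^2+x^2\nu\ge0$. So it vanishes, with $x=2$ and $\nu=1$. Then $N-F$ has square $-1$ and is orthogonal to the characteristic class $K$, which is impossible.

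We claim that some ruling has $R\cdot F=1$. If there is no $(-1)$-curve, this follows from (T2) and the two bounds above.

Otherwise let $C$ be a $(-1)$-curve. The lattice $N^\perp$ is negative definite, and contains $C$ and all ordinary curves. So by (7), $C$ meets exactly one ordinary curve $R_1$ and exactly one head $S$. They lie in different connected components of $R$, since $c(S)+c(R_1)<\frac12$.

Suppose the claim fails. Then every ruling has one horizontal head and one horizontal ordinary curve, and both are sections.

- *$S$ is a $(-2)$-curve.* Take $F=S+2C+R_1$. The horizontal head is adjacent to $R_1$, so $c(R_1)\ge\frac16$. Then $c(S)<\frac13$, so $S$ is isolated. So the horizontal ordinary curve is also adjacent to $R_1$. This gives $c(R_1)\ge\frac14$, contradicting (7).
- *$S$ is a $(-3)$-curve.* Then $c(R_1)<\frac16$, so $R_1$ is not adjacent to a head. It is not isolated, since otherwise $C+R$ would be negative definite. Let $R_2$ be a neighbour of $R_1$, and take $F=S+3C+2R_1+R_2$. The horizontal head must be adjacent to $R_2$, and the horizontal ordinary curve must be adjacent to $S$. So $R_1$ ends a chain of length 3, and $c(R_1)\ge\frac18$. Also $c(S)\ge\frac25$. This contradicts (7).

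This proves the claim. Take a ruling with $R\cdot F=1$, and let $\sigma\subset R$ be its section. By (T4), each reducible fibre is $[2,1,2]$ or $[3,1,2,2]$. Since $N\cdot F=1$, one end of such a fibre is a head and the other end is ordinary. The section $\sigma$ meets one of the two ends.

If $\sigma$ is a head, it has at most one neighbour in $R$, so there is at most one reducible fibre.

If $\sigma$ is ordinary, it meets at most one head. It also meets at most one ordinary end, since otherwise $N^\perp$ would contain a chain $[1,2,\dots,2,1]$. So there are at most two reducible fibres, and if there are two, $\sigma$ meets them at opposite ends.

By Lemma 3.1, $F$ is good. This last contradiction proves Theorem D. ∎

## 7. Proofs of the main results

### Proof of Theorem A

**Resolution.** Near each singular point choose a Darboux chart in $\mathbb C^2/G$, with $G\subset U(2)$ and $\omega=dd^c|z|^2$. Choose a tame $J_0$ that is standard in these charts. Let $\mu:M\to X$ be the minimal resolution, with exceptional divisor $D$.

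Take an effective divisor supported on $D$ whose negative is relatively ample. A positively curved metric on the corresponding line bundle gives a function $\psi$ with logarithmic poles along $D$, such that $dd^c\psi$ extends to a Kähler form near $D$. After a local change of potential at the nodes, the components of $D$ are orthogonal for this form.

Let $\chi$ be a cutoff function with arbitrarily small support, and let $\widetilde\max$ denote a regularized maximum. For $0<\delta\ll\epsilon\ll1\ll a$, put
$$\varphi=\widetilde\max\big(|z|^2+\epsilon\chi\log|z|,\ \delta\psi-a\big).$$
This function is strictly plurisubharmonic. It equals $|z|^2$ outside a small ball, and equals $\delta\psi-a$ near $D$. Replacing $\omega$ by $dd^c\varphi$ gives a symplectic form $\tilde\omega$ on $M$. It tames $J_0$, and its class is close to $\mu^*[\omega]$.

Write $-K_M=P+\Delta$ with $P=\mu^*c_1(X)$. Since the resolution is minimal, $\Delta$ is effective and supported on $D$. For small $\delta$ we have
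$$P^2>0,\qquad P\cdot\tilde\omega>0,\qquad(2K_M+D)\cdot\tilde\omega<0.$$
In particular $K_M\cdot\tilde\omega<0$. So $M$ is rational or ruled, by Liu [L] and Ohta–Ono [OO].

Suppose $M$ is ruled over a surface of genus $g\ge1$. Then it has a $J_0$-holomorphic ruling [Z], and the spheres of $D$ lie in its fibres. Contract the reducible fibres homologically to smooth ones. The class $P$ projects to $-K_0-bF$, where $b\ge0$ and $K_0$ is the canonical class of a minimal ruled surface. Hence
$$P^2\le8(1-g)-4b\le0,$$
a contradiction.

So $(M,\tilde\omega,D)$ is admissible. By Theorem D it has a general model $I$.

**A complex structure on $X$.** Quotient surface singularities are determined by their resolution graphs [Br], and the symmetries of these graphs are induced by automorphisms. So there is a biholomorphism between the germs of $I$ and $J_0$ along $D$ that preserves each component.

This germ of diffeomorphism is isotopic to the identity through germs preserving $D$. To see this, recall that each connected component of $D$ is a chain or a three-armed star. Start with the trivalent sphere, or with an end of the chain. An orientation-preserving diffeomorphism of $S^2$ fixing at most three points is isotopic to the identity relative to them. The normal derivative is null-homotopic because $\pi_2(GL_2^+(\mathbb R))=0$. Now proceed outwards. On each later sphere the map is already the identity near one node, and there is at most one further node. The mapping class group of a disc with at most one marked point is trivial, so the same argument applies.

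After an isotopy we may therefore assume that $I=J_0$ near $D$. Then $I$ descends to an orbifold complex structure on $X$. The resulting surface is rational, and it is projective because its singularities are rational.

The class $\mu^*[\omega]$ lies in the forward cone. It is positive on every exceptional class, since such a class has a $J_0$-holomorphic representative that is not supported on $D$. By Lemma 4.1, $\mu^*[\omega]$ is positive on all $I$-curves outside $D$. By the Nakai–Moishezon criterion for real classes, $[\omega]$ contains an orbifold Kähler form $\omega'$.

Near each singular point, replace a potential $\phi$ of $\omega'$ by $\widetilde\max(\phi+\epsilon\chi\log|z|,\ |z|^2-a)$. So we may assume that $\omega'=\omega$ near the singular points.

**Comparing the two forms.** Resolve both $\omega$ and $\omega'$ using the same $\varphi$, inside the region where they agree. The resulting forms $\tilde\omega$ and $\tilde\omega'$ are cohomologous and agree near $D$. Since $I$ is a model, they are joined by symplectic forms that are nondegenerate on $D$.

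McDuff–Opshtein [MO, Theorem 1.2.12] prove that, on a rational manifold, two such forms are joined by cohomologous symplectic forms $\tilde\omega_t$ that all agree near $D$.

Inside that neighbourhood, replace $dd^c\varphi$ by $dd^c\,\widetilde\max(\varphi,|z|^2-a')$ with $a'$ very large. This turns $\tilde\omega_t$ into a path of cohomologous orbifold symplectic forms on $X$. Linear interpolation of potentials joins its two ends to $\omega$ and $\omega'$. By Moser's theorem, $\omega$ is the pull-back of $\omega'$ under an orbifold diffeomorphism. Hence $\omega$ is Kähler. ∎

### Proof of Corollary B

Since $b_2=1$, the class $c_1$ is a positive multiple of $[\omega]$. By Theorem A, $X$ is a log del Pezzo surface of Picard number one. Such a surface has nonnegative orbifold Euler characteristic [KM] and at most four singular points [Be]. If its smooth locus is simply connected, it has at most three singular points, by the solution of the algebraic Montgomery–Yang problem in the preprint [JPP]. ∎

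### Proof of Corollary C

The "if" direction is the known construction of pinwheels as vanishing cycles [ES], together with the uniqueness of the monotone form on $Y$.

Conversely, disjoint pinwheels have disjoint neighbourhoods that are standard rational homology balls $B_{p_i,q_i}$ [Kh]. Replace them by neighbourhoods of the singularities $\frac1{p_i^2}(1,p_iq_i-1)$, as in [ES, §3.1]. The rational cohomology and the classes $c_1$ and $[\omega]$ are unchanged. So the resulting orbifold $X$ is monotone, and by Theorem A it is a log del Pezzo surface.

Such a surface has no local-to-global obstructions to deformation [HP, Proposition 3.1]. So $X$ has a $\mathbb Q$-Gorenstein smoothing. As a smooth manifold, the smoothing is obtained by gluing the balls $B_{p_i,q_i}$ back in. Every self-diffeomorphism of $\partial B_{p,q}$ extends over $B_{p,q}$ [P]. So the smoothing is diffeomorphic to $Y$. ∎
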